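\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem*{Tilings}{Theorem}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Rigidity of convex surfaces in anti-de Sitter space]{Rigidity of Convex Surfaces in Anti-de Sitter $3$-Space and of Flippable Tilings of Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare, in anti-de Sitter geometry, hyperbolic vertex links like those by which Bowers, Bowers and Pratt proved the rigidity of circle polyhedra. We show that two closed convex spacelike surfaces with the same induced metric and the same left holonomy are congruent. No regularity is assumed. For hyperbolic cone metrics this removes the smallness hypothesis from a uniqueness theorem of Prosanov, and so completes the extension of Thurston's earthquake theorem to such metrics. The method also shows that a flippable tiling of a given hyperbolic surface is determined by its white metric.
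\end{abstract}

\subjclass[2020]{52C25, 53C45, 53C50, 57K35}
\keywords{anti-de Sitter space, convex surface, rigidity, earthquake, flippable tiling}

\maketitle

\section*{Introduction}

Glue finitely many convex hyperbolic polygons edge to edge into a closed oriented surface $S$ of genus at least two, with more than $2\pi$ of angle around each vertex. Now let the polygons slide past one another along the edges, always in the same sense. A hole opens at each vertex. If the amounts of sliding are well chosen, convex polygons fill the holes and the result is a hyperbolic surface without singular points. Seen in three dimensions, the original polygons are the faces of a convex polyhedral surface in anti-de Sitter space, and the amounts of sliding are its dihedral angles. The holonomy of this surface is a pair of representations of $\pi_1S$, and the \emph{left} one uniformizes the new hyperbolic surface.

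Do the induced metric and the left holonomy determine a convex surface? When the induced metric is hyperbolic, the surface is pleated and the sliding is an earthquake. Mess~\cite{Mess} showed that the question is then answered by Thurston's earthquake theorem~\cite{Thurston}: the surface exists and is unique. Bonsante, Mondello and Schlenker~\cite{BMS} proved the same for metrics of constant curvature less than $-1$, and related questions for smooth surfaces are surveyed in~\cite{Schlenker}. For cone metrics, Fillastre~\cite{Fillastre} treated the Fuchsian case, in which the two holonomies are required to be equal. Prosanov~\cite{ProsanovAdS} then proved that every hyperbolic cone metric with cone angles greater than $2\pi$ is realized with every Fuchsian left holonomy. He obtained uniqueness for sufficiently small cone metrics and left the general case open. We settle it.

\begin{MainTheorem}
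Let $d$ be a hyperbolic cone metric on $S$ with all cone angles greater than $2\pi$, and let $\rho$ be a Fuchsian representation of $\pi_1S$. Up to isometry, there is exactly one future-convex Cauchy surface with induced metric $d$ in a maximal globally hyperbolic anti-de Sitter spacetime with left holonomy $\rho$.
\end{MainTheorem}

Existence here is Prosanov's theorem, and uniqueness is what we add. The surfaces in question need not be polyhedral, since they may be bent along infinitely many edges. In fact the nature of the metric plays no role, and we prove the following.

\begin{MainTheorem}[General]
Let $\gamma$ and $\gamma'$ be convex surfaces in anti-de Sitter space, in the sense of Section~\ref{sec:convex}, that induce the same path metric on $S$ and have the same left holonomy. Then $\gamma'=\gamma k$ for a constant $k$. In particular, the surfaces are congruent and their right holonomies are conjugate.
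\end{MainTheorem}

This stands to the earthquake theorem as Pogorelov's uniqueness theorem~\cite{Pogorelov} for arbitrary convex surfaces stands to Cauchy's. The closest result we know in this generality is Prosanov's rigidity of Fuchsian hyperbolic manifolds with arbitrary convex boundary~\cite{ProsanovFuchsian}. In flat spacetimes, the analogous problem was solved for smooth surfaces by Trapani and Valli~\cite{TV}, and for polyhedral ones by Fillastre and Prosanov~\cite{FP}. Our theorem concerns uniqueness only, and we prove no existence result for general metrics. Nor does it address problems with data on two surfaces, one on each side of the convex core. For recent work on those see Prosanov, Schlenker and Smith~\cite{PSS} and, in hyperbolic geometry, Dular and Schlenker~\cite{DS}.

The polyhedral case of the proof shares its use of hyperbolic links with Bowers, Bowers and Pratt~\cite{BBP}. They attach to each vertex of a circle polyhedron an invariantly defined hyperbolic polygon, its link. They compare corresponding links by an arm lemma, which rests on following a distance along the hyperbolic translation that lengthens a side. A count over the graph then finishes the argument as in Cauchy's proof. Our vertices also have hyperbolic links, and our arm lemma, in Section~\ref{sec:arm}, also follows one function along the translation that lengthens a side. Our count is different, because counting signs gives no contradiction in higher genus. We add up the increments of the function instead of their signs. This count can be written as an integral, and in Sections~\ref{sec:general} and~\ref{sec:proof} we show that it survives the passage to arbitrary convex surfaces.

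Several other ingredients have precedents. Left frames go back to Mess~\cite{Mess} and to Krasnov and Schlenker~\cite{KS}. Comparing two immersions through a quaternion-valued function is the idea of a spin transformation~\cite{KPP}. For smooth surfaces, our integral formula is in the tradition of Herglotz~\cite{Herglotz}. The use of subharmonic conformal factors for singular metrics is due to Reshetnyak~\cite{Reshetnyak}.

The problem also has a two-dimensional side. The tilings described in the first paragraph, with the original polygons colored white and the holes black, are the \emph{flippable tilings} of Fillastre and Schlenker~\cite{FS}. They proved that the symmetric ones, which correspond to Fuchsian surfaces, are determined by the cone metric obtained by gluing the white tiles. We treat all of them.

\begin{Tilings}
A flippable tiling of a given closed hyperbolic surface is determined by its handedness and its white metric. It is also determined by its handedness and its black metric.
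\end{Tilings}

The definitions and the proof are in Section~\ref{sec:tilings}.

\section{Preliminaries}

\subsection{Anti-de Sitter space}
We compute in the algebra $\mathbb C\oplus\mathbb Cj$ of split quaternions, in which $j^2=1$ and $jz=\bar zj$ for $z\in\mathbb C$. The norm $n(\alpha+\beta j)=|\alpha|^2-|\beta|^2$ is multiplicative, and $G=\{n=1\}$ is a group isomorphic to $\mathrm{SL}_2(\mathbb R)$. With the metric induced by $-n$, it is a Lorentzian manifold of curvature $-1$. \emph{Anti-de Sitter space} is $G/\{\pm1\}$; we work in $G$ and allow for signs.

At the point $1$, the vector $i$ is declared future-directed and the spacelike plane $\mathbb Cj$ has the orientation of $\mathbb C$. The group $G\times G$ acts by the isometries $X\mapsto kXl^{-1}$. It preserves both orientations and is transitive on orthonormal frames compatible with them. In the chart
\begin{equation}\label{eq:chart}
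(\zeta,t)\longmapsto \frac{1+it+\zeta j}{\sqrt{1+t^2-|\zeta|^2}},\qquad \zeta\in\mathbb C,\quad t\in\mathbb R,
\end{equation}
totally geodesic planes appear as affine planes.

We identify the hyperbolic plane $\mathbb H^2$ with $\{FiF^{-1}:F\in G\}$ and its oriented frame bundle with $G/\{\pm1\}$. Multiplying $F$ on the right by $e^{sj/2}$ translates the frame a distance $s$ along its first axis. Multiplying by $e^{i\vartheta/2}$ rotates it through the angle $\vartheta$.

\subsection{Convex surfaces}\label{sec:convex}
Let $\widetilde S$ be the universal cover of $S$.

\begin{Definition}[Convex surface]
A \emph{convex surface} is a map $\gamma:\widetilde S\to G$ with the following two properties.
\begin{enumerate}
\item[(i)] Each $q\in\widetilde S$ has a neighborhood that $\gamma$, followed by an element of $G\times G$ taking $\gamma(q)$ to $1$, maps homeomorphically and preserving orientation onto a graph $t=f(\zeta)$ in the chart~\eqref{eq:chart}. Here $f$ is a convex function on a disk about $0$, with Lipschitz constant less than $1$.
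\item[(ii)] There are representations $\rho_L,\rho_R:\pi_1S\to G/\{\pm1\}$, the \emph{left} and \emph{right holonomies}, with $\gamma(\eta q)=\pm\rho_L(\eta)\gamma(q)\rho_R(\eta)^{-1}$ for all $\eta\in\pi_1S$.
\end{enumerate}
\end{Definition}

Condition (i) says that the surface is future-convex and has spacelike support planes.\footnote{By symmetry, all that follows holds also for past-convex surfaces, and with right holonomy in place of left.} We always take the disk so small that the support planes of the graph are uniformly spacelike. The tangent vectors of a Lipschitz curve on the graph lie in support planes, so its length is comparable to the Euclidean length of its projection. The \emph{induced metric} $d$ is the resulting path metric. It is locally bi-Lipschitz to the distance in the coordinate $\zeta$.

At almost every point $f$ is differentiable, and the tangent plane defines a metric tensor $g$ there. Nearby support planes converge to this tangent plane, so $d$ is asymptotic near the point to the constant metric $g$. Suppose now that $\gamma$ and $\gamma'$ induce the same $d$. The change between their graph coordinates is bi-Lipschitz, hence differentiable almost everywhere, and by the preceding sentence it carries $g$ to $g'$ almost everywhere.

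By the measurable Riemann mapping theorem there are \emph{isothermal coordinates} $z=x+iy$, quasiconformal in $\zeta$, in which $g=e^{2\varphi}|dz|^2$ almost everywhere. They make $S$ a closed Riemann surface. Both this structure and the functions $\varphi$ depend only on $d$.

\subsection{Left frames}
A \emph{coframe} is a complex $1$-form $\sigma=\sigma_1+i\sigma_2$ with $\sigma_1,\sigma_2$ orthonormal for $g$ and positively oriented, for instance $\sigma=e^\varphi dz$. Wherever $\gamma$ has a tangent plane, with future unit normal $N$, the \emph{left frame} is the element $F\in G$, unique up to sign, such that
\begin{equation}\label{eq:frame}
d\gamma\,\gamma^{-1}=F\,\sigma j\,F^{-1},\qquad N\gamma^{-1}=FiF^{-1}.
\end{equation}
The first equation alone determines $\pm F$. Replacing $\sigma$ by $e^{i\vartheta}\sigma$ replaces $F$ by $Fe^{-i\vartheta/2}$, and the isometry $X\mapsto kXl^{-1}$ replaces $F$ by $kF$.

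On a smooth surface, the shape operator $B$ is defined by $dN=d\gamma\circ B$. We use $\sigma$ to view $B$ as a symmetric real matrix acting on $\mathbb C=\mathbb R^2$. For a graph in the chart~\eqref{eq:chart}, the second fundamental form is a positive multiple of the Hessian of $f$, so convexity means $B\ge0$.

\begin{Lemma}\label{lem:structure}
On a smooth spacelike surface,
\begin{equation}\label{eq:structure}
F^{-1}dF=\tfrac12\bigl(i\tau+(\sigma+iB\sigma)j\bigr),
\end{equation}
where $\tau$ is the real form with $d\sigma=-i\tau\wedge\sigma$. If $\sigma=e^\varphi dz$, then $\tau=*d\varphi$ and $\Delta\varphi=e^{2\varphi}(1+\det B)$.
\end{Lemma}

\begin{proof}
Put $R=\gamma^{-1}F$, so that $\gamma=FR^{-1}$, $d\gamma=F\sigma jR^{-1}$ and $N=FiR^{-1}$. Write $2F^{-1}dF=i\tau+aj$ and $2R^{-1}dR=i\tau_R+a_Rj$. Differentiating $\gamma=FR^{-1}$ gives $\tau_R=\tau$ and $a-a_R=2\sigma$. Differentiating $N=FiR^{-1}$ then gives $a+a_R=2iB\sigma$. This proves~\eqref{eq:structure}.

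The Maurer--Cartan equations read $da=-i\tau\wedge a$, $da_R=-i\tau\wedge a_R$ and $d\tau=\frac i2a\wedge\bar a$. Hence $d\sigma=-i\tau\wedge\sigma$ and $d\tau=(1+\det B)\,\sigma_1\wedge\sigma_2$. The last assertion follows since $d(e^\varphi dz)=-i\,{*d\varphi}\wedge e^\varphi dz$.
\end{proof}

\subsection{A congruence condition}\label{sec:congruence}
Let $\gamma$ and $\gamma'$ induce the same metric, and take their left frames $F$ and $F'$ with respect to the same coframe. Write
\begin{equation}\label{eq:M}
M=F^{-1}F'=p+iu+\beta j,\qquad p,u\in\mathbb R,\quad\beta\in\mathbb C.
\end{equation}
This is defined almost everywhere, up to sign. Replacing $\sigma$ by $e^{i\vartheta}\sigma$ fixes $p$ and $u$ and replaces $\beta$ by $e^{i\vartheta}\beta$. Thus $\pm\beta$ is a tangent vector, and
\[
u^2,\qquad |\beta|^2,\qquad \Phi=u\,\beta\,\bar\sigma
\]
do not depend on any choice. If $\gamma$ and $\gamma'$ have the same left holonomy, then a deck transformation $\eta$ multiplies both frames on the left by $\pm\rho_L(\eta)$. So \emph{the two functions and the $1$-form $\Phi$ descend to the closed surface $S$}. This is the only use we make of the holonomy.

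\begin{Lemma}\label{lem:congruence}
If $u=0$ and $\beta=0$ almost everywhere, then $\gamma'=\gamma k$ for a constant $k\in G$.
\end{Lemma}

\begin{proof}
Since $n(M)=1$ we have $M=\pm1$, so $d\gamma\,\gamma^{-1}=d\gamma'\,\gamma'^{-1}$ almost everywhere by~\eqref{eq:frame}. The map $\gamma^{-1}\gamma'$ is locally Lipschitz in the graph coordinates of $\gamma$, and its differential vanishes almost everywhere. It is therefore constant.
\end{proof}

\section{Links and Cauchy's Argument}\label{sec:links}

\subsection{The link of a vertex}
Call a convex surface \emph{polyhedral} if $\widetilde S$ is divided, invariantly under $\pi_1S$, into compact convex hyperbolic polygons that $\gamma$ maps isometrically into planes, with a positive bending angle $\theta_e$ along each edge $e$. We describe how the left frame changes along an edge and across it.

\begin{Lemma}\label{lem:edge}
Parametrize an edge with bending angle $\theta$ by arclength $s$, and use the coframe with $\sigma=ds$ along it. The left frames of the faces to its right and to its left are
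\begin{equation}\label{eq:edge}
F_-(s)=F_-(0)\,e^{sj/2},\qquad F_+(s)=F_-(0)\,e^{(s-\theta)j/2}.
\end{equation}
The first formula holds also along any geodesic within a face.
\end{Lemma}

\begin{proof}
The first formula is~\eqref{eq:structure} with $B=0$, since $\tau$ vanishes along a geodesic in this coframe. For the second, apply an isometry so that the edge is $s\mapsto e^{sj}$ and $F_-(0)=1$. The isometry $X\mapsto e^{-\theta j/2}Xe^{\theta j/2}$ fixes the edge pointwise and takes the vector $ij$ at $1$ to $(\cosh\theta)\,ij+(\sinh\theta)\,i$. It therefore carries the plane of the right face to the plane of the left face. It multiplies left frames by $e^{-\theta j/2}$.
\end{proof}

Walk counterclockwise around a vertex $v$. Within a face the point $FiF^{-1}$ of $\mathbb H^2$ determined at $v$ stays put, while the frame turns through the face angle. On crossing an edge $e$, the point moves a distance $\theta_e$ along the axis of the frame. It traces out a closed hyperbolic polygon, the \emph{link} $L(v)$. The exterior angles of $L(v)$ are the face angles at $v$, and its side lengths are the dihedral angles. Each edge of the surface contributes one side to the link of each of its endpoints.

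\subsection{What becomes of the argument in higher genus}
In Cauchy's proof, and in its version for circle polyhedra~\cite{BBP}, each edge is marked by the sign of the difference between its two dihedral angles. An arm lemma forces at least four sign changes around a marked link. On a sphere, Euler's formula leaves no room for so many.

In the color code of~\cite{BBP}, where black measurements are fixed and green ones vary, our links have black angles and green sides. But Euler's formula no longer gives a contradiction, and it cannot. By~\cite{ProsanovAdS}, a single cone metric has many non-congruent convex realizations, with different left holonomies.

Equality of the left holonomies places corresponding links $L(v)$ and $L'(v)$ in one and the same hyperbolic plane, equivariantly. We can then compare their positions as well as their shapes, and $u^2$ is the measurement we use. We shall sum its increments over all sides of all links, first vertex by vertex and then edge by edge.

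\section{The Arm Lemma for Polyhedral Surfaces}\label{sec:arm}

Let $\gamma$ and $\gamma'$ be polyhedral, with the same induced metric and the same left holonomy. Superimpose their two decompositions. This divides $S$ into finitely many convex polygons, each lying in a face of both surfaces. Along each edge $e$ of the common subdivision, \eqref{eq:edge} holds for $\gamma$ and $\gamma'$ with angles $\theta,\theta'\ge0$ that are not both zero.

The function $u^2$ has a value at each corner of each polygon. A counterclockwise walk around an endpoint $v$ of $e$ crosses $e$ from one corner to the next. Let $\Delta(e,v)$ be the resulting increment of $u^2$. It is the change in $u^2$ along the corresponding sides of the two links.

\begin{Lemma}[Arm Lemma]\label{lem:arm}
If $v$ and $w$ are the endpoints of $e$, then $\Delta(e,v)+\Delta(e,w)\ge0$. If equality holds, then along both sides of $e$ we have $u=0$ and $\beta$ is parallel to $e$.
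\end{Lemma}

\begin{proof}
Parametrize $e$ from $v$ to $w$ by $s\in[0,\ell]$. At $v$, on the right of $e$, write
\[
M=(p_0+\beta_1j)+i(u_0+\beta_2j),
\]
where $\beta=\beta_1+i\beta_2$ there. Translate the two frames along their axes by distances $r$ and $r'$. Since $j$ anticommutes with $i$, this replaces $M$ by
\[
e^{-rj/2}Me^{r'j/2}=(p_0+\beta_1j)\,e^{(r'-r)j/2}+i\,(u_0+\beta_2j)\,e^{(r+r')j/2}.
\]
Thus $u$ becomes $U\bigl(\frac{r+r'}2\bigr)$, where $U(r)=u_0\cosh r+\beta_2\sinh r$.

Put $m=(\theta+\theta')/2>0$. By~\eqref{eq:edge}, $u$ equals $U(s)$ on the right of $e$ and $U(s-m)$ on the left. The walk around $v$ crosses $e$ from right to left, and the walk around $w$ crosses it from left to right. Therefore
\begin{align*}
\Delta(e,v)+\Delta(e,w)&=U(-m)^2-U(0)^2+U(\ell)^2-U(\ell-m)^2\\
&=\int_0^\ell\!\!\int_{-m}^0(U^2)''(s+r)\,dr\,ds .
\end{align*}
Now $(U^2)''=2U'^2+2U^2$, which is positive unless $u_0=\beta_2=0$. In that case $u$ and $\im\beta$ vanish along both sides of $e$.
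\end{proof}

\begin{Theorem}\label{thm:poly}
The general Main Theorem holds for polyhedral surfaces.
\end{Theorem}

\begin{proof}
Each link closes up, so the increments $\Delta(e,v)$ around a vertex $v$ sum to zero. Hence the sum of all increments over $S$ is zero. Grouping them by edges, we see that equality holds in Lemma~\ref{lem:arm} for every edge.

Each polygon has a corner at which two non-parallel edges meet. There $u=0$, and $\beta$ is parallel to both edges, so $M=\pm1$. By Lemma~\ref{lem:edge}, $M$ changes by conjugation along geodesics in the polygon, so $M=\pm1$ throughout. Apply Lemma~\ref{lem:congruence}.
\end{proof}

\begin{Remark}\label{rem:link}
On each polygon $\im\Phi=\frac12d(u^2)$. So $d\im\Phi$ is a measure carried by the edges, and $2\,d\im\Phi$ gives an edge $e$ the mass $\Delta(e,v)+\Delta(e,w)$. The Arm Lemma thus says that $d\im\Phi\ge0$, and the double count is Stokes' theorem. In this form neither statement mentions vertices or edges.
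\end{Remark}

\section{The Arm Lemma for General Convex Surfaces}\label{sec:general}

We prove $d\im\Phi\ge0$ in general by smoothing. The difficulty is that smoothings of isometric surfaces are no longer isometric. Moreover, the shape operators converge at best as measures, so no error term may involve them. We therefore compare the smoothings conformally.

\subsection{A formula for conformal surfaces}
Let $\gamma$ and $\gamma'$ be smooth spacelike immersions of a planar domain, with coframes $\sigma=e^\varphi dz$ and $\sigma'=e^{\varphi'}dz$, shape operators $B$ and $B'$, and left frames $F$ and $F'$. Define $p$, $u$ and $\beta$ by~\eqref{eq:M}, and put
\[
\psi=\min(\varphi,\varphi'),\qquad P=e^{\varphi+\psi}B,\qquad P'=e^{\varphi'+\psi}B',\qquad Q=\tfrac12(P+P').
\]

\begin{Lemma}\label{lem:formula}
The locally Lipschitz form $\Phi=e^\psi u\beta\,d\bar z$ satisfies, almost everywhere,
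\[
d\Phi=\Bigl[e^{2\psi}\bigl(|\beta|^2+2u^2\bigr)+\tfrac12\,pu\tr(P'-P)+i\bigl(\beta\,\overline{Q\beta}+u^2\tr Q\bigr)+E\Bigr]dx\wedge dy,
\]
where $|E|\le C\bigl(|\nabla\varphi-\nabla\varphi'|+|e^\varphi-e^{\varphi'}|\bigr)$. The constant $C$ depends only on upper bounds for $|p|$, $|u|$, $|\beta|$, $e^\varphi$ and $e^{\varphi'}$.
\end{Lemma}

\begin{proof}
Put $b=B\sigma$ and $b'=B'\sigma'$. Let $\hat\sigma$, $\hat b$ and $\hat\tau$ be the averages of the unprimed and primed forms. Substitute~\eqref{eq:structure} in $dM=M\,F'^{-1}dF'-F^{-1}dF\,M$ and compare components:
\begin{align}
du&=\tfrac12p(\tau'-\tau)+\im\bigl(\beta\,\overline{\hat\sigma}\bigr)-\re\bigl(\beta\,\overline{\hat b}\,\bigr),\label{eq:du}\\
d\beta+i\hat\tau\beta&=\tfrac12p(\sigma'-\sigma)+\tfrac i2p\,(b'-b)+iu\hat\sigma-u\hat b.\label{eq:dbeta}
\end{align}
Since $d(e^\psi d\bar z)=i\,{*d\psi}\wedge e^\psi d\bar z$, we have
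\[
d\Phi=du\wedge\beta e^\psi d\bar z+u\,\bigl(d\beta+i\beta\,{*d\psi}\bigr)\wedge e^\psi d\bar z .
\]
The forms $\tau'-\tau$ and $\hat\tau-{*d\psi}$ are bounded by $|\nabla\varphi-\nabla\varphi'|$. The forms $\sigma'-\sigma$ and $\hat\sigma-e^\psi dz$ are bounded by a constant times $|e^\varphi-e^{\varphi'}|$. None of these four multiplies $b$ or $b'$, so the terms containing them go into $E$.

Note that $e^\psi b=P\,dz$, $e^\psi b'=P'dz$ and $e^\psi\hat b=Q\,dz$. For $v\in\mathbb C$ and a symmetric matrix $A$,
\begin{gather*}
\re(v\,d\bar z)\wedge d\bar z=-i\bar v\,dx\wedge dy,\qquad \im(v\,d\bar z)\wedge d\bar z=\bar v\,dx\wedge dy,\\
A\,dz\wedge d\bar z=-i\tr A\,dx\wedge dy .
\end{gather*}
Also $\re(\beta\,\overline{Q\,dz})=\re\bigl((Q\beta)\,d\bar z\bigr)$, because $Q$ is symmetric. Up to error terms, \eqref{eq:du} therefore contributes $e^{2\psi}|\beta|^2+i\beta\,\overline{Q\beta}$, and \eqref{eq:dbeta} contributes $\frac12pu\tr(P'-P)+2e^{2\psi}u^2+iu^2\tr Q$.
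\end{proof}

\subsection{Smoothing}

\begin{Lemma}\label{lem:smoothing}
Let $\gamma$ be a convex surface and $z$ an isothermal coordinate near $q$. Let $F$ be the left frame for $\sigma=e^\varphi dz$. On every sufficiently small disk $D$ about $z(q)$ there are smooth spacelike immersions $\gamma_\nu$, with coframes $e^{\varphi_\nu}dz$ and shape operators $B_\nu\ge0$, such that
\begin{enumerate}
\item[(i)] $e^{\varphi_\nu}$, $F_\nu$ and $\int_De^{2\varphi_\nu}\tr B_\nu\,dx\,dy$ are bounded independently of $\nu$;
\item[(ii)] $\varphi_\nu\to\varphi$ in $W^{1,1}(D)$ and almost everywhere;
\item[(iii)] $F_\nu\to\pm F$ almost everywhere.
\end{enumerate}
\end{Lemma}

\begin{proof}
After an isometry, the surface near $q$ is the graph of a convex function $f$. On a slightly smaller disk $V$, let $f_\nu$ be mollifications of $f$. They are smooth and convex, and have the same Lipschitz bound. They converge uniformly to $f$, and their gradients converge almost everywhere.

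The graphs of the $f_\nu$ are uniformly spacelike. So their metrics $g_\nu$ are uniformly comparable to $|d\zeta|^2$, and their points and unit normals stay in a compact set. By the second equation of~\eqref{eq:frame}, the left frames are bounded. The total mean curvature $\int\tr B_\nu\,dA$ is at most a constant times $\int_V\Delta f_\nu$, which is bounded by the divergence theorem.

\emph{Coordinates.} Extend the Beltrami coefficients of $g_\nu$ and $g$ by zero outside $V$. They are bounded by a constant less than $1$ and converge almost everywhere. Hence the principal solutions $w_\nu$ of the Beltrami equations converge locally uniformly to the principal solution $w$ for $g$, and so do their inverses; see~\cite[Chapter~5]{AIM}. On $V$, each $w_\nu$ is a smooth diffeomorphism.

Near $q$ we have $z=\Psi\circ w$ with $\Psi$ conformal. Let $\gamma_\nu$ be the graph of $f_\nu$, parametrized by $\zeta=w_\nu^{-1}(\Psi^{-1}(z))$. On a fixed disk $D_1$ about $z(q)$, and for large $\nu$, these are smooth conformal immersions. They converge uniformly to $\gamma$.

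\emph{Conformal factors.} By Lemma~\ref{lem:structure}, $\varphi_\nu$ is subharmonic, and hence so is $e^{2\varphi_\nu}$. The areas $\int e^{2\varphi_\nu}$ are bounded, so the mean value inequality bounds $e^{\varphi_\nu}$ locally uniformly. This completes (i).

The $\varphi_\nu$ have no subsequence tending to $-\infty$ locally uniformly, because the area of a fixed smaller disk is bounded below. By the compactness theorem for subharmonic functions~\cite[Theorems 3.2.12 and 3.2.13]{Hormander}, a subsequence converges in $L^1_{\mathrm{loc}}$ to a subharmonic function $\varphi_\infty\not\equiv-\infty$, and the gradients converge in $L^1_{\mathrm{loc}}$ as well. We may assume convergence almost everywhere.

\emph{Frames.} Choose $F_\nu$ smoothly on $D_1$. By~\eqref{eq:structure}, on compact subsets,
\[
|d(e^{\varphi_\nu}F_\nu)|\le C\bigl(1+|\nabla\varphi_\nu|+e^{2\varphi_\nu}\tr B_\nu\bigr).
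\]
So $e^{\varphi_\nu}F_\nu$ is bounded in $W^{1,1}_{\mathrm{loc}}$. By Rellich's theorem a further subsequence converges almost everywhere. Since $e^{\varphi_\infty}>0$ almost everywhere, $F_\nu$ converges almost everywhere to a $G$-valued function $F_\infty$.

Finally, $d\gamma_\nu=e^{\varphi_\nu}F_\nu\,dz\,jF_\nu^{-1}\gamma_\nu$ is locally bounded and converges almost everywhere. Hence $\gamma$ is locally Lipschitz in $z$, and
\[
d\gamma\,\gamma^{-1}=e^{\varphi_\infty}F_\infty\,dz\,jF_\infty^{-1}.
\]
Quasiconformal maps are differentiable almost everywhere and preserve null sets, so the chain rule applies and~\eqref{eq:frame} holds almost everywhere in the coordinate $z$. Comparing the two equations gives $\varphi_\infty=\varphi$ and $F_\infty=\pm F$. Any disk $D$ with closure in $D_1$ will do.
\end{proof}

\subsection{The general arm lemma}
Let $\gamma$ and $\gamma'$ be convex surfaces with the same induced metric. Let $u$, $\beta$ and $\Phi$ be as in Section~\ref{sec:congruence}, and let $dA=e^{2\varphi}dx\,dy$.

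\begin{Lemma}[General Arm Lemma]\label{lem:generalarm}
Every point lies in an isothermal coordinate disk $D$, on which $u$, $\beta$ and $\Phi$ are bounded, with the following property. For every smooth $\chi\ge0$ with compact support in $D$,
\[
I(\chi):=-\int d\chi\wedge\im\Phi\ \ge\ 0 .
\]
If $I(\chi)=0$, then
\[
-\int d\chi\wedge\re\Phi=\int\chi\,\bigl(|\beta|^2+2u^2\bigr)\,dA .
\]
\end{Lemma}

\begin{proof}
The two surfaces share the coordinate $z$ and the function $\varphi$. Apply Lemma~\ref{lem:smoothing} to each on a common disk $D$, and apply Lemma~\ref{lem:formula} to the pair $\gamma_\nu,\gamma'_\nu$. We mark the resulting quantities with the index $\nu$.

Both $\varphi_\nu$ and $\varphi'_\nu$ tend to $\varphi$ in $W^{1,1}(D)$, and both are bounded above. Hence $E_\nu\to0$ in $L^1(D)$. Moreover
\[
\Phi_\nu\to\Phi\qquad\text{and}\qquad e^{2\psi_\nu}\bigl(|\beta_\nu|^2+2u_\nu^2\bigr)\to e^{2\varphi}\bigl(|\beta|^2+2u^2\bigr)
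\]
boundedly and almost everywhere. The signs in Lemma~\ref{lem:smoothing}(iii) do not matter, since these expressions are quadratic in $M$.

Put $W_\nu=\re\bigl(\beta_\nu\overline{Q_\nu\beta_\nu}\bigr)+u_\nu^2\tr Q_\nu$. By convexity $P_\nu,P'_\nu\ge0$, so $W_\nu\ge0$. Multiply the formula of Lemma~\ref{lem:formula} by $\chi$, integrate by parts, and take imaginary parts. In the limit,
\[
I(\chi)=\lim_{\nu\to\infty}\int\chi\,W_\nu\,dx\,dy\ \ge\ 0 .
\]

Suppose that $I(\chi)=0$, and take real parts instead. It remains to show that
\[
T_\nu=\tfrac12\,p_\nu u_\nu\tr(P'_\nu-P_\nu)-\im\bigl(\beta_\nu\overline{Q_\nu\beta_\nu}\bigr)
\]
satisfies $\int\chi T_\nu\to0$. We have $\frac12|\tr(P'_\nu-P_\nu)|\le\tr Q_\nu$. Also $|Q\beta|^2\le\tr Q\cdot\re(\beta\,\overline{Q\beta})$ for any $Q\ge0$. Hence $|T_\nu|\le C\,(W_\nu\tr Q_\nu)^{1/2}$.

Because $\psi_\nu$ is the smaller of $\varphi_\nu$ and $\varphi'_\nu$,
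\[
2\tr Q_\nu\le e^{2\varphi_\nu}\tr B_\nu+e^{2\varphi'_\nu}\tr B'_\nu ,
\]
and the right side has bounded integral by Lemma~\ref{lem:smoothing}(i). The Cauchy--Schwarz inequality now gives
\[
\int\chi|T_\nu|\le C\Bigl(\int\chi W_\nu\Bigr)^{1/2}\longrightarrow0 . \qedhere
\]
\end{proof}

\section{The Proof of the Main Theorem}\label{sec:proof}

Let $\gamma$ and $\gamma'$ be convex surfaces with the same induced metric and the same left holonomy. Then $\Phi$ is a bounded measurable $1$-form on the closed Riemann surface $S$. Choose a smooth partition of unity $\chi_1,\dots,\chi_n$ on $S$, with each $\chi_k$ supported in a disk given by Lemma~\ref{lem:generalarm}.

Since $\sum d\chi_k=0$, the numbers $I(\chi_k)$ sum to zero. They are non-negative, so all of them vanish. The second part of the lemma then applies to each $\chi_k$, and summing over $k$ gives
\[
\int_S\bigl(|\beta|^2+2u^2\bigr)\,dA=-\sum_k\int d\chi_k\wedge\re\Phi=0 .
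\]
Thus $u$ and $\beta$ vanish almost everywhere, and Lemma~\ref{lem:congruence} gives $\gamma'=\gamma k$. This proves the general Main Theorem.

We turn to cone metrics. Prosanov~\cite{ProsanovAdS} proves that $(S,d)$ embeds isometrically as a future-convex Cauchy surface in a maximal globally hyperbolic anti-de Sitter spacetime with left holonomy $\rho$. For uniqueness, recall from~\cite{Mess} that such a spacetime is determined by its two holonomies. Its universal cover is the domain of dependence of its limit curve, which is the graph of a circle homeomorphism.

A support plane of a lifted convex Cauchy surface has the limit curve on one side. This excludes timelike planes. It also excludes all lightlike planes except those dual to points of the curve, and these do not meet the domain. So the support planes are spacelike, and the lift is a convex surface in the sense of Section~\ref{sec:convex}. By the general Main Theorem, two such lifts with the same metric and left holonomy differ by a right translation. This translation conjugates their holonomies, so it induces an isometry of the spacetimes carrying one surface to the other. \qed

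\section{Flippable Tilings of Hyperbolic Surfaces}\label{sec:tilings}

Let $h$ be a hyperbolic metric on $S$. We follow Fillastre and Schlenker~\cite{FS}.

\begin{Definition}[Flippable tiling]
A \emph{flippable tiling} of $(S,h)$ is a tiling by finitely many convex polygons, each black or white, whose sides are covered by finitely many geodesic segments with disjoint interiors, called \emph{edges}. Each bank of each edge consists of one white side and one black side. The two white sides along an edge have equal length. Finally, a traveler along any edge, in either direction, always meets the same color first on the right bank. This color is the \emph{handedness} of the tiling.
\end{Definition}

Gluing the two white sides along every edge produces a closed surface, which is identified with $S$ up to isotopy by collapsing the black tiles. It carries a hyperbolic cone metric, the \emph{white metric}. The \emph{black metric} is defined in the same way. We regard both as metrics on $S$ up to isotopy.

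\begin{Theorem}
Two flippable tilings of $(S,h)$ with the same handedness coincide if they have the same white metric, or if they have the same black metric.
\end{Theorem}

\begin{proof}
Exchanging the colors gives a flippable tiling of the opposite handedness, so it suffices to treat the white metric. Lift both tilings to $\mathbb H^2$. Each tiling places the faces of the universal cover of the white surface isometrically in $\mathbb H^2$. It therefore assigns to every frame on a face a frame $F\in G/\{\pm1\}$ of $\mathbb H^2$. Both assignments $F$ and $F'$ are equivariant under the holonomy of $h$.

Suppose that black comes first. Along an edge whose black sides have length $\theta$, the white side on the left bank lies a distance $\theta$ behind the one on the right bank. This is precisely~\eqref{eq:edge}. Lemma~\ref{lem:arm} and the count in Theorem~\ref{thm:poly} use only~\eqref{eq:edge} and the common equivariance, so they give $F'=\pm F$. If white comes first, then~\eqref{eq:edge} holds with $\theta,\theta'\le0$. The inequality of Lemma~\ref{lem:arm} is reversed for every edge, and the conclusion is the same.

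Thus the two tilings place the white surface in $\mathbb H^2$ by the same map. The sides of the white tiles are the lines of discontinuity of this map, so the white tiles coincide. The edges are then the same, and so are the black tiles.
\end{proof}

\end{document}
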